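\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Theo}{Theorem}[section]
\newtheorem{lem}[Theo]{Lemma}
\newtheorem{prop}[Theo]{Proposition}
\theoremstyle{remark}
\newtheorem{Rema}[Theo]{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\vt}{\vartheta}
\newcommand{\bq}{\bar q}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}

\title[Axisymmetric Boussinesq system]{The sharp integrability threshold for the Navier-Stokes-Boussinesq system with axisymmetric data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the three-dimensional viscous Boussinesq system with heat conductivity $\kappa\ge0$ and square integrable axisymmetric data without swirl. We prove global well-posedness when the initial velocity is in $L^3$ and the initial density is in weak $L^3$, with an algebraic growth bound independent of $\kappa$. We then show that the exponent $3$ for the density is optimal when $\kappa=0$. A fluid at rest, with a compactly supported density lying in $L^p$ for every $p<3$, may evolve in uncountably many ways without any external force.
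\end{abstract}
\maketitle

\section{Introduction}
A viscous incompressible fluid driven by buoyancy is described by the Boussinesq system
\begin{equation}\label{B}
\left\{\begin{array}{l}
\partial_tv+v\cdot\nabla v-\Delta v+\nabla p=\rho e_z,\qquad (t,x)\in\RR_+\times\RR^3,\\
\partial_t\rho+v\cdot\nabla\rho=\kappa\Delta\rho,\\
\Div v=0,\\
v_{|t=0}=v_0,\quad\rho_{|t=0}=\rho_0.
\end{array}\right.
\end{equation}
The unknowns are the velocity $v$, the pressure $p$ and the density or temperature fluctuation $\rho$. The vector $e_z$ is the vertical unit vector and $\kappa\ge0$. By a \emph{Leray solution} we mean a distributional solution such that $v$ and $\rho$ are weakly continuous from $\RR_+$ to $L^2$, $\nabla v\in L^2_\loc(\RR_+;L^2)$, and
$$
\frac12\|v(t)\|_{L^2}^2+\int_0^t\|\nabla v\|_{L^2}^2\,ds\le\frac12\|v_0\|_{L^2}^2+\int_0^t\!\!\int_{\RR^3}\rho v^z\,dx\,ds,\qquad t\ge0.
$$
No symmetry is required in this definition. Such solutions exist for all square integrable data, even when $\kappa=0$ \cite{DP1}.

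Since \eqref{B} contains the Navier-Stokes equation, it is natural to look for large regular solutions among the axisymmetric flows without swirl,
$$
v=v^r(t,r,z)e_r+v^z(t,r,z)e_z,\qquad\rho=\rho(t,r,z),\qquad x=(x_h,z),\quad r=|x_h|.
$$
The vorticity is then $\omega=\omega_\theta e_\theta$, and $\zeta=\omega_\theta/r$ solves
\begin{equation}\label{zeta}
\partial_t\zeta+v\cdot\nabla\zeta-\Big(\Delta+\frac2r\partial_r\Big)\zeta=-\frac{\partial_r\rho}r.
\end{equation}
For $\rho=0$, Ladyzhenskaya \cite{La} and Ukhovskii and Yudovich \cite{UY} deduced global regularity from this equation. Abidi, Hmidi and Keraani \cite{AHK} treated the case $\kappa=0$ for densities supported away from the axis. Hmidi and Rousset \cite{HR} removed the condition on the support, and Houamed and Zerguine \cite{HZ} later lowered the regularity of the velocity. Their results are the following.

\begin{Theo}[\cite{HR,HZ}]\label{known}
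Let $(v_0,\rho_0)$ be axisymmetric, with $v_0$ divergence free and without swirl.
\begin{enumerate}
\item If $\kappa\ge0$, $v_0\in H^1$, $\omega_0/r\in L^2$ and $\rho_0\in L^2\cap B^0_{3,1}$, then \eqref{B} has a unique global solution with $v\in\mathcal C(\RR_+;H^1)\cap L^2_\loc(\RR_+;H^2)\cap L^1_\loc(\RR_+;B^1_{\infty,1})$. For $\kappa$ in a bounded set, $\|v(t)\|_{H^1}\le C_0e^{C_0t}$.
\item If $\kappa=0$, global well-posedness holds for $v_0\in H^{\frac12}\cap\dot B^0_{3,1}$ and $\rho_0\in L^2\cap\dot B^0_{3,1}$.
\end{enumerate}
\end{Theo}

In the first statement the Besov space $B^0_{3,1}\subsetneq L^3$ may be replaced by $L^p$ with $p>3$. The exponent $3$ also appears in the small data theory of Danchin and Paicu in Lorentz spaces \cite{DP2}. For the transport-Stokes system, in which inertia is neglected, Mecherbet and Sueur \cite{MS} proved uniqueness in $L^1\cap L^3$ and asked about lower integrability, and Inversi \cite{In} obtained a refinement of Yudovich type.

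This exponent is not dictated by the scaling of \eqref{B}, for which the critical space of densities is $L^1$. With heat diffusion, axisymmetric global well-posedness does hold for $\rho_0\in L^1$ \cite{HHZ}. Moreover, a force bounded in $L^2$ is enough for the global regularity of the velocity \cite{HZ}. One may therefore ask for which $p$ the problem with $\kappa=0$ is well-posed for $\rho_0\in L^2\cap L^p$. We prove that this is the case exactly when $p\ge3$. The positive part reads as follows.

\begin{Theo}\label{thm1}
Let $\kappa\ge0$. Let $v_0\in L^2$ be axisymmetric, divergence free and without swirl, and let $\rho_0\in L^2$ be axisymmetric.
\begin{enumerate}
\item There is an axisymmetric Leray solution without swirl such that $v$ belongs to $\mathcal C((0,\infty);H^1)\cap L^2_\loc((0,\infty);H^2)$ and
\begin{equation}\label{growth}
\|v(t)\|_{H^1}\le C_0\big(t+t^{-\frac12}\big)^5,\qquad t>0.
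\end{equation}
The constant $C_0$ depends only on $\|v_0\|_{L^2}$ and $\|\rho_0\|_{L^2}$.
\item Assume that $v_0\in L^3$, and that $\rho_0\in L^{3,\infty}$ if $\kappa=0$. Then $v\in\mathcal C(\RR_+;L^2\cap L^3)$ and there is no other Leray solution with the same data.
\end{enumerate}
\end{Theo}

Our main result is that uniqueness fails below this threshold.

\begin{Theo}\label{thm2}
Let $\kappa=0$ and $v_0=0$. There is a compactly supported axisymmetric function $\rho_0$, smooth away from the origin, with
$$
|\rho_0(x)|\le C_\eps|x|^{-1-\eps}\quad\text{for every }\eps>0,\qquad\text{hence}\quad\rho_0\in\bigcap_{1\le p<3}L^p,
$$
for which \eqref{B} has uncountably many Leray solutions. These solutions are axisymmetric without swirl, satisfy the energy equality, and
$$
v\in\mathcal C(\RR_+;H^1)\cap L^2_\loc(\RR_+;H^2),\qquad\rho\in\mathcal C(\RR_+;L^p)\quad\text{for }1\le p<3.
$$
\end{Theo}

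Some comments are in order.

\begin{Rema}
Theorem \ref{thm1} covers all the data of Theorem \ref{known}. It includes the case $v_0\in H^{\frac12}$ suggested in \cite{HR}, and all square integrable densities with $|\rho_0(x)|\le C|x|^{-1}$. If $v_0\in H^1$, then \eqref{growth} and the local theory give $\|v(t)\|_{H^1}\le C_0(1+t)^5$ uniformly in $\kappa\in[0,\infty)$. The exponent $5$ has not been optimized.
\end{Rema}

\begin{Rema}
For $\kappa=0$, the uniqueness in Theorem \ref{thm1} is a large data counterpart of \cite{DP2}. We give a Lagrangian proof in the spirit of \cite{MS,In}. Related results for $\kappa>0$ are in \cite{BH}. Some assumption on $v_0$ beyond finite energy is needed even when $\rho_0=0$, by the preprint \cite{CIJP}.
\end{Rema}

\begin{Rema}
The density in Theorem \ref{thm2} is odd in $z$, and the proof uses this. We do not treat densities of one sign.
\end{Rema}

We now describe the proofs. For \eqref{growth} we regard $\rho e_z$ as a given force, as in \cite{HZ}. We subtract from $\zeta$ the solution of \eqref{zeta} without convection, which is a parabolic version of the change of unknown of \cite{HR}. The resulting inequalities are sublinear, and this is why the bound is algebraic.

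For Theorem \ref{thm2} we nest infinitely many unstable structures, with growth rates tending to infinity, so that a perturbation travels from arbitrarily small scales to a fixed scale in finite time. This scheme, with the final compactness argument, was used for the two-dimensional Euler equation by Coiculescu \cite{Co}. Cascades across scales are also the basis of \cite{Ch,HQSZ1} and, for the Navier-Stokes equation, of \cite{HQSZ2}, where a signed transfer between scales appears.

The building blocks of \cite{Co} are exact steady states. Here there is no nontrivial compactly supported state of rest, so we use thin horizontal layers subject to the Rayleigh-Taylor instability. At small scales inertia is negligible, and a layer of thickness $\ell$ and amplitude $\lambda/\ell$ evolves at the rate $\lambda$. Up to a power of its aspect ratio, its $L^p$ norm is $\lambda\ell^{\frac3p-1}$. Thus $\lambda$ may tend to infinity when $p<3$.

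Two difficulties remain. First, the layers are not steady and disturb each other, so that we must construct a solution in which they all stay close to equilibrium for a long time. We do this by adjusting their unstable modes with Brouwer's theorem. Second, we cannot follow a layer once its instability has developed, and yet we must know that it excites the next one. The key observation is that a layer is seen from afar only through its moment $\int z\rho\,dx$, and that the derivative of this moment is essentially the viscous dissipation of the layer. The signal received by the next layer therefore has a sign, whatever the nonlinear dynamics may be.

Section \ref{prelim} contains the notation and some classical tools. Section \ref{spectral} is devoted to the linear instability of one layer, and Section \ref{apriori} to the a priori estimates. In Section \ref{transfer} we pass the instability from one layer to the next. The theorems are proved in Section \ref{proofs}.

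\section{Preliminaries}\label{prelim}
We write $X\lesssim Y$ for $X\le CY$, and $C_0$ for constants depending on the data. In estimates involving a large integer $k$, the notation $X\lessapprox Y$ means $X\le C(\log k)^CY$. We abbreviate $\|\cdot\|_{L^p(\RR^3)}$ to $\|\cdot\|_p$, and $\mathcal P$ is the Leray projector.

A \emph{smooth solution} is an axisymmetric solution without swirl whose data lie in every $H^s$. By the Lipschitz bound of Theorem \ref{known}(1) and the usual energy estimates, it is global, stays in every $H^s$, and depends continuously on its data.

We use two classical results. The first is Kato's local theory \cite{Ka} together with weak-strong uniqueness \cite{SW}; see also \cite{LR}. The force only adds to Duhamel's formula a term bounded in $L^2\cap L^\infty$.

\begin{prop}\label{Kato}
Let $v$ be a Leray solution of the Navier-Stokes equation with datum $v_0\in L^2\cap L^3$ and a force in $L^\infty_\loc(\RR_+;L^2)$. On some interval $[0,T]$ it coincides with the mild solution, which belongs to $\mathcal C([0,T];L^2\cap L^3)$ and satisfies $t^{\frac14}\|v(t)\|_6+t^{\frac12}\|v(t)\|_\infty\to0$ as $t\to0$.
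\end{prop}

A Leray solution with $v\in\mathcal C([0,T];L^3)$ has $v\in L^4([0,T];L^4)$ and hence satisfies the energy equality. The second result comes from the DiPerna-Lions theory \cite{DL} and from Nash's estimate \cite{Na}.

\begin{prop}\label{DL}
Let $v\in L^2([0,T];H^1)$ be divergence free, $\kappa\ge0$ and $\rho_0\in L^2$. The second equation of \eqref{B} has a unique solution in $L^\infty([0,T];L^2)$. It satisfies $\|\rho(t)\|_p\le\|\rho_0\|_p$ for $1\le p\le\infty$, and
$$
\|\rho(t)\|_{L^{3,\infty}}\lesssim\|\rho_0\|_{L^{3,\infty}},\qquad(\kappa t)^{\frac14}\|\rho(t)\|_3\lesssim\|\rho_0\|_2.
$$
If $\kappa=0$ and $\rho_0\in L^p$ with $p<\infty$, then $\rho\in\mathcal C([0,T];L^p)$.
\end{prop}

Let $\mu(s)=s\log(e+1/s)$, which is increasing. The next lemma combines the criteria of Nagumo and Osgood.

\begin{lem}\label{Osgood}
Let $T\le1$ and let $Z$ be measurable with $0\le Z(t)\le C\sqrt t$ on $[0,T]$. If
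$$
Z(t)\le\int_0^t\Big(\frac{Z(s)}{4s}+Cs^{-\frac14}\mu(Z(s))\Big)ds\quad\text{on }[0,T],
$$
then $Z=0$.
\end{lem}
\begin{proof}
Write the right-hand side as $t^{\frac14}W(t)$. Then $W(0+)=0$ and $W'\le Ct^{-\frac12}\mu(W)$, so that $W=0$ by Osgood's lemma.
\end{proof}

We finally introduce the setting of Theorem \ref{thm2}. A function is \emph{symmetric} if it is axisymmetric and odd in $z$. A vector field $u=(u^h,u^z)$ is \emph{symmetric} if it is axisymmetric without swirl, with $u^h$ even and $u^z$ odd in $z$. Smooth solutions preserve this symmetry. A smooth symmetric divergence free field satisfies
$$
u(0)=0,\qquad\nabla u(0)=\partial_zu^z(0)\,J,\qquad J=\operatorname{diag}(-\tfrac12,-\tfrac12,1).
$$
Let $\cH$ be the space of symmetric divergence free fields in $\dot H^1(\RR^3)$, with $\langle u,u'\rangle=\int\nabla u:\nabla u'$. The Stokes velocity generated by a density $f$ is
$$
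Kf=(-\Delta)^{-1}\mathcal P(fe_z)=\cG\star f,\qquad\cG(x)=\frac1{8\pi}\Big(\frac{e_z}{|x|}+\frac{zx}{|x|^3}\Big).
$$
The symbol of $K$ is $|\xi|^{-4}(-\xi_3\xi_h,|\xi_h|^2)$, and $\langle Kf,u\rangle=\int fu^z$ for $u\in\cH$.

For $G\in\RR$ and $M=e^{GJ}$ we set $K_Gf=M^{-1}\big(K(f\circ M^{-1})\big)\circ M$. A computation on the symbol gives
\begin{equation}\label{mult}
K_G=\mathfrak m_G(D)K,\qquad\mathfrak m_G(\xi)=\frac{|\xi|^4}{(e^G|\xi_h|^2+e^{-2G}\xi_3^2)^2}.
\end{equation}
For $|G|,|G'|\le\frac1{10}$ we have $\frac12\le\mathfrak m_G\le2$ and $|\mathfrak m_G-\mathfrak m_{G'}|\lesssim|G-G'|$. All estimates on $K_G$ refer to this range.

Since $u^z$ vanishes on $\{z=0\}$, the Hardy and Sobolev inequalities give
\begin{equation}\label{Hardy}
\|u^z\|_{L^2(|z|\le5)}+\|u\|_6\lesssim\|u\|_\cH,\qquad u\in\cH.
\end{equation}
Duality and the bound $\|\nabla^2Kf\|_2\le\|f\|_2$ then show that, for $f$ symmetric and supported in $\{|z|\le5\}$,
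\begin{equation}\label{K1}
\|K_Gf\|_\cH+\|K_Gf\|_{W^{1,6}}+\|K_Gf\|_\infty\lesssim\|f\|_2.
\end{equation}
Without any condition on the support, Plancherel's theorem and a splitting of the kernel give
\begin{equation}\label{K2}
\|\nabla K\Div\Phi\|_2\le\|\Phi\|_2,\qquad\|Kf\|_\infty\lesssim\|f\|_1^{\frac23}\|f\|_\infty^{\frac13},\qquad\|\nabla K_Gf\|_\infty\lesssim\|f\|_2^{\frac23}\|f\|_\infty^{\frac13}.
\end{equation}

\section{About a spectral problem}\label{spectral}
Fix a radial function $\chi\in\mathcal C_c^\infty(\RR^2)$ supported in the unit disc, with $0\le\chi\le1$ and $\chi(0)=1$. Let $h\ne0$ be a smooth odd function supported in $\{2\le|z|\le4\}$, to be chosen below. The reference layer of radius $k$ is
$$
\bq_k(x)=\chi^2(x_h/k)\,g(z),\qquad g=h^{(4)}.
$$
We first check that it is almost at rest.

\begin{lem}\label{layer}
The numbers $b_k=\|K\bq_k\|_\cH^2$ are bounded above and below by positive constants, and
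\begin{gather}
\|K_G\bq_k\|_{W^{1,\infty}}+\|(K_G\bq_k)^z\|_2+\|K_G\bq_k\cdot\nabla\bq_k\|_2\lesssim k^{-1},\label{P1}\\
\|u\cdot\nabla\bq_k\|_2\lesssim\|u\|_\cH,\qquad\|u^h\cdot\nabla_h\bq_k\|_2\lesssim k^{-\frac13}\|u\|_\cH,\qquad u\in\cH.\label{P2}
\end{gather}
\end{lem}
\begin{proof}
Let $\psi(\xi)=k^2|\widehat{\chi^2}(k\xi_h)|\,|\widehat h(\xi_3)|$. The Fourier transform of $K_G\bq_k$ is bounded by $C|\xi_h||\xi_3|\psi$, and that of its vertical component by $C|\xi_h|^2\psi$. This gives the first two bounds in \eqref{P1}, and $\|K_G\bq_k\|_2\lesssim1$. The third bound follows since $|\nabla_h\bq_k|\lesssim k^{-1}$. Next,
$$
b_k=c\int|\xi_h|^2|\widehat{\chi^2}(\xi_h)|^2\frac{\xi_3^8|\widehat h(\xi_3)|^2}{(\xi_3^2+k^{-2}|\xi_h|^2)^2}\,d\xi
$$
is positive, increasing in $k$ and bounded. Finally, \eqref{P2} follows from \eqref{Hardy} and $\|\nabla_h\bq_k\|_3\lesssim k^{-\frac13}$.
\end{proof}

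For $u\in\cH$ we define
$$
B_ku=-\partial_z\bq_k\,u^z,\qquad\cA_k=KB_k,\qquad F_k=K(\partial_z\cG\cdot\nabla\bq_k).
$$
Since $\langle\cA_ku,u'\rangle=-\int\partial_z\bq_k\,u^zu'^z$, the operators $\cA_k$ are compact, self-adjoint and uniformly bounded on $\cH$. They describe the Rayleigh-Taylor instability of the layer. The vectors $F_k$ are bounded in $\cH$ and represent the action of a dipole placed at the origin. The goal of this section is to show that such a dipole excites the fastest modes.

\begin{prop}\label{RT}
The function $h$ can be chosen so that, for some $c>0$, all large $k$ and $0\le\tau\le61\log k$,
$$
\|e^{\tau\cA_k}\|\le2e^\tau,\qquad\langle e^{\tau\cA_k}F_k,F_k\rangle\ge ck^{-\frac1{100}}e^\tau.
$$
\end{prop}
\begin{proof}
Define $\cA_\infty$ and $F_\infty$ by replacing $\bq_k$ with $g(z)$. By dominated convergence, $\cA_k\to\cA_\infty$ strongly and $F_k\to F_\infty$ in $\cH$.

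A field $u\in\cH$ is determined by the horizontal Fourier transform of $u^z$, which depends only on $m=|\xi_h|$ and $z$. Up to a constant factor, this identifies $\cH$ with the direct integral, for the measure $m\,dm$, of the spaces of odd functions $\phi\in H^2(\RR)$ with the norms
$$
|\phi|_m^2=\int_\RR\big(m^{-2}|\phi''|^2+2|\phi'|^2+m^2|\phi|^2\big)dz.
$$
On each fibre $\cA_\infty$ acts as the compact operator $\cA(m)$ with quadratic form $-\int g'\phi^2$. Its largest eigenvalue is positive, because $g'$ takes negative values. This eigenvalue is continuous in $m$. It is also $O(\min(m,m^{-2}))$, because $\|\phi'\|_{L^\infty}^2\le m|\phi|_m^2$ and $\|\phi\|_{L^2}\le m^{-1}|\phi|_m$. Hence
$$
\gamma=\max_{m,\phi}\ |\phi|_m^{-2}\int_\RR(-g')\phi^2\,dz
$$
is attained and positive. A maximizing pair satisfies
\begin{equation}\label{ODE}
\gamma m^{-2}(\partial_z^2-m^2)^2\phi=-g'\phi.
\end{equation}

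\emph{Choice of $h$.} Fix $0\ne h_0\in\mathcal C_c^\infty((0,1))$. For $d\in[2,3]$ let $h$ be the odd function equal to $h_0(z-d)$ for $z>0$. The corresponding maximum $\gamma(d)$ is continuous in $d$. We claim that for some $d$ there is a maximizing pair with $\phi'(0)\ne0$.

Otherwise every maximizer, being smooth and odd, vanishes to third order at $0$. Take one for the parameter $d$, and let $d'>d$. Translate its restriction to $\{z>0\}$ to the right by $d'-d$, and extend the result by zero and by oddness. This gives a competitor for $d'$ with quotient $\gamma(d)$. It vanishes on an interval, so it cannot solve \eqref{ODE}. Thus $\gamma(d')>\gamma(d)$.

On the other hand, multiply $\phi$ by an even cut-off at scale $\eps$ which vanishes on $[-\eps,\eps]$. This changes $|\phi|_m^2$ by $O(\eps^3)$. Translating both halves by $\eps$ towards the origin, we get $\gamma(d-\eps)\ge\gamma(d)-O(\eps^3)$. The continuous function $\gamma$ thus has zero left derivative on $(2,3]$, so it is constant. This contradiction proves the claim.

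We fix such a $d$ and such a pair $(m_*,\phi_*)$, and multiply $h$ by a positive constant so that $\gamma=1$. In particular $\cA_\infty\le1$.

\emph{The lower bound.} The horizontal Fourier transform of $\cG^z$ is $\cG_m(z)=\frac1{4m}(1+m|z|)e^{-m|z|}$, the fundamental solution of $m^{-2}(\partial_z^2-m^2)^2$. The component $F(m)$ of $F_\infty$ represents the linear form $\phi\mapsto\int g'\cG_m'\phi$. By \eqref{ODE},
$$
\langle F(m_*),\phi_*\rangle_{m_*}=-\int\cG_{m_*}'\,m_*^{-2}(\partial_z^2-m_*^2)^2\phi_*\,dz=\phi_*'(0)\ne0.
$$
Let $f$ be continuous, with $0\le f\le1$, $f(1)=1$ and $f=0$ on $(-\infty,1-10^{-4}]$. The function $m\mapsto\langle f(\cA(m))F(m),F(m)\rangle_m$ is continuous, nonnegative, and positive at $m_*$. Hence $2c:=\langle f(\cA_\infty)F_\infty,F_\infty\rangle>0$. By strong convergence, $\langle f(\cA_k)F_k,F_k\rangle\ge c$ for large $k$. The spectral theorem gives $\langle e^{\tau\cA_k}F_k,F_k\rangle\ge ce^{(1-10^{-4})\tau}$, which is enough.

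\emph{The upper bound.} Let $\|u\|_\cH=1$. Write $u=u_1+u_2$, where $u_1$ carries the frequencies $|\xi|\le k^{-\frac12}$. Then $\|u_2\|_2\le k^{\frac12}$. Oddness and Bernstein's inequality in $z$ give $\|u_1^z\|_{L^2(|z|\le5)}\lesssim k^{-\frac14}$. Decompose $\chi(x_h/k)u_2=\tilde u+\nabla\pi$ with $\tilde u\in\cH$. We have
$$
\|\tilde u\|_\cH\le1+Ck^{-\frac12},\qquad\|\nabla^2\pi\|_2=\|u_2\cdot\nabla(\chi(x_h/k))\|_2\lesssim k^{-\frac12}.
$$
Since $\partial_z\pi$ is odd in $z$, Hardy's inequality yields $\|\chi(x_h/k)u^z-\tilde u^z\|_{L^2(|z|\le5)}\lesssim k^{-\frac14}$. Therefore
$$
\langle\cA_ku,u\rangle\le\langle\cA_\infty\tilde u,\tilde u\rangle+Ck^{-\frac14}\le1+Ck^{-\frac14},
$$
and the upper bound follows.
\end{proof}

\section{A priori estimates}\label{apriori}
\subsection{General smooth solutions}
\begin{prop}\label{Strong}
Every smooth solution satisfies \eqref{growth}, with $C_0$ depending only on $\|v_0\|_2$ and $\|\rho_0\|_2$.
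\end{prop}
\begin{proof}
We have $\|\rho(t)\|_2\le\|\rho_0\|_2$, and the energy identity gives $\|v(t)\|_2+\|\omega\|_{L^2([0,t];L^2)}\le C_0(1+t)$. We also use the standard inequality
\begin{equation}\label{enst}
\frac d{dt}\|\omega\|_2^2+\|\nabla\omega\|_2^2\lesssim\|\omega\|_2^6+\|\rho_0\|_2^2,
\end{equation}
and the identity $\|\nabla\omega\|_2^2=\|\nabla\omega_\theta\|_2^2+\|\zeta\|_2^2$.

Fix $t>0$. Set $\delta=\min(t,1)$ and $E=C_0(t+t^{-\frac12})$ with $C_0$ large. There is $s_0\in[t-\delta,t-\delta/2]$ with $\|\omega(s_0)\|_2\le E$. Applying \eqref{enst} on $[s_0,s_0+cE^{-4}]\subset[s_0,t]$, we find $s_1$ in this interval with
$$
\|\omega(s_1)\|_2\lesssim E,\qquad\|\zeta(s_1)\|_2\le\|\nabla\omega(s_1)\|_2\lesssim E^3.
$$
From now on all time norms are taken on $[s_1,t]$, whose length is at most $1$. Set $Y=\|\omega\|_{L^\infty L^2}+\|\nabla\omega\|_{L^2L^2}$. Agmon's inequality gives $\|v\|_{L^4L^\infty}\lesssim Y$.

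Let $a$ solve $\partial_ta-\Delta a=\mathcal P(\rho e_z)$ with $a(s_1)=0$, and let $\zeta_a=(\operatorname{curl}a)_\theta/r$. By maximal regularity for the heat equation,
$$
\|\zeta_a\|_{L^8L^2}\lesssim\|\nabla^2a\|_{L^8L^2}\lesssim\|\rho_0\|_2.
$$
The function $\zeta_a$ solves \eqref{zeta} without the convection term. Hence $\Gamma=\zeta-\zeta_a$ satisfies
$$
\partial_t\Gamma+v\cdot\nabla\Gamma-\Big(\Delta+\frac2r\partial_r\Big)\Gamma=-\Div(v\zeta_a).
$$
Since $-\int\frac2r\Gamma\partial_r\Gamma\,dx\ge0$, the $L^2$ estimate gives $\|\Gamma\|_{L^\infty L^2}\lesssim E^3+\|v\|_{L^4L^\infty}\|\zeta_a\|_{L^4L^2}$. Thus
$$
\|\zeta\|_{L^8L^2}\le C_0(E^3+Y).
$$
In the enstrophy balance the stretching term is $\int v^r\zeta\omega_\theta\,dx$. It is bounded by $\|v\|_6\|\zeta\|_2\|\omega\|_3\lesssim\|\zeta\|_2\|\omega\|_2^{\frac32}\|\nabla\omega\|_2^{\frac12}$. As $\|\omega\|_{L^{12/5}L^2}\le E^{\frac56}Y^{\frac16}$, we obtain
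$$
Y^2\lesssim E^2+\|\zeta\|_{L^8L^2}\|\omega\|_{L^{12/5}L^2}^{\frac32}\|\nabla\omega\|_{L^2L^2}^{\frac12}\le E^2+C_0(E^3+Y)E^{\frac54}Y^{\frac34}.
$$
It follows that $Y\le C_0E^5$.
\end{proof}

\subsection{Layered solutions}
Until the end of Section \ref{transfer} we take $\kappa=0$ and $v_0=0$. Set
$$
\ell_k=(k!)^{-20},\qquad\lambda_k=\prod_{j=3}^k(\log j)^3,\qquad T_k=\frac{(\log k)^5}{\lambda_k},\qquad t_k=\frac{61\log k}{\lambda_k}.
$$
We only use indices $k\ge k_0$, where $k_0$ is a sufficiently large integer. Implicit constants are independent of $k_0$ and of the number of layers. The sequences $T_k$ and $t_k$ are decreasing, and
\begin{equation}\label{times}
\lambda_k\ge2^k,\qquad t_k\le T_{k+1}\le T_k\le1,\qquad\lambda_kt_{k+1}\le1,\qquad\lambda_{k-1}t_k\log k\le1.
\end{equation}

A \emph{layered solution} is the smooth solution with initial density
\begin{equation}\label{data}
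\rho_0(x)=\sum_{k=k_0}^n\frac{\lambda_k}{\ell_k}(\bq_k+\sigma_k)\Big(\frac x{\ell_k}\Big),
\end{equation}
where each $\sigma_k$ is smooth, symmetric, supported in $\operatorname{supp}\bq_k$, and $\|\sigma_k\|_{H^3}\le\frac12k^{-\frac34}$. Let $\rho_k$ be the $k$-th term transported by $v$, with $\rho_k=0$ for $k>n$, and let $U_k=K\rho_k$. By incompressibility and \eqref{K2}, we have at all times
\begin{equation}\label{size}
\|\rho_k\|_p\lesssim k^{\frac2p}\lambda_k\ell_k^{\frac3p-1},\qquad\|U_k\|_\infty\lesssim k^{\frac43}\lambda_k\ell_k.
\end{equation}
In particular $\|\rho_0\|_2$ is small. We write $v=\sum_kU_k+w$, so that $w$ contains the effects of inertia.

\begin{lem}\label{inertia}
For $0<t\le1$ we have $\|v(t)\|_{H^{7/4}}\le1$ and $\|\nabla w(t)\|_\infty\lesssim t^{-\frac14}$. In particular $|w(t,x)|\lesssim t^{-\frac14}|x|$.
\end{lem}
\begin{proof}
The first bound uses only the smallness of $\|\rho_0\|_2$. It follows by continuity from
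$$
\|v(t)\|_{H^{7/4}}\lesssim\int_0^t(t-s)^{-\frac78}\big(\|v(s)\|_{H^{7/4}}^2+\|\rho_0\|_2\big)ds.
$$
Next, $\partial_tw-\Delta w=K\Div(\rho v)-\mathcal P(v\cdot\nabla v)$ and $w(0)=-K\rho_0$. Hence
$$
\|\nabla w(t)\|_\infty\lesssim t^{-\frac14}\|\nabla K\rho_0\|_6+\int_0^t\Big((t-s)^{-\frac34}\|\rho v\|_2+(t-s)^{-\frac78}\|v\cdot\nabla v\|_4\Big)ds.
$$
We conclude by using $\|\nabla K\rho_0\|_6\lesssim\|\rho_0\|_2$, the embedding $H^{7/4}\subset L^\infty\cap W^{1,4}$, and $w(t,0)=0$.
\end{proof}

We describe each layer in coordinates deformed by the linear strain of the larger ones, a device familiar from vortex layer constructions (see \cite{LS}). Let $U_{<k}=\sum_{j<k}U_j$ and $U_{>k}=\sum_{j>k}U_j$. Define $G_k$, $M_k$ and $q_k$ by
$$
G_k(t)=\int_0^t\partial_zU^z_{<k}(s,0)\,ds,\qquad M_k=e^{G_kJ},\qquad\rho_k(t,\ell_kM_ky)=\frac{\lambda_k}{\ell_k}q_k(t,y).
$$
Then
\begin{equation}\label{U}
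U_k(x)=\lambda_k\ell_kM_k(K_{G_k}q_k)\Big(\frac{M_k^{-1}x}{\ell_k}\Big)=\lambda_k\ell_k\int\cG\Big(\frac x{\ell_k}-M_ky\Big)q_k(y)\,dy.
\end{equation}
Quantities attached to the layer $k$ will also be viewed as functions of its own time $\tau=\lambda_kt$, and we put $\beta=1+\tau^{-\frac14}$. Note that $\int\beta\,d\tau\lessapprox1$ over the interval $0\le t\le T_k$. The transport equation becomes
$$
\partial_\tau q_k+V_k\cdot\nabla q_k=0,\qquad V_k=K_{G_k}q_k+u_k,
$$
where the symmetric divergence free field $u_k$ is given by
\begin{equation}\label{u}
u_k(y)=\frac{M_k^{-1}}{\lambda_k\ell_k}\Big(U_{<k}(x)-\nabla U_{<k}(0)x+U_{>k}(x)+w(x)\Big),\qquad x=\ell_kM_ky.
\end{equation}
In particular $\|q_k\|_\infty\lesssim1$ and $\|q_k\|_1\lesssim k^2$. The deviation $\vt_k=q_k-\bq_k$ solves
\begin{equation}\label{theta}
\partial_\tau\vt_k+V_k\cdot\nabla\vt_k=-V_k\cdot\nabla\bq_k,\qquad\vt_k(0)=\sigma_k.
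\end{equation}
We say that the layer $k$ is \emph{calm} on a time interval if $\|\vt_k\|_2\le k^{-\frac14}$ there. Finally we set $Q_k=\{|y_h|\le k+1,\ 1\le|y_3|\le5\}$.

\begin{prop}\label{calm}
Let $k\le n$ and $T\le T_k$. Assume that the layers $j<k$ are calm for $t\in[0,T]$. Then the following hold for $t\in[0,T]$.
\begin{enumerate}
\item $|G_k|\lessapprox k^{-\frac14}$. If $\|\vt_j\|_2\le j^{-\frac34}$ on $[0,T]$ for all $j<k$, then $|G_k|\lessapprox k^{-\frac34}$. These bounds also hold for $k=n+1$.
\item All the $\rho_j$ with $j\ge k$ are supported in $\{|x|\le k^2\ell_k\}$, and $|u_k(y)|\le k^{-10}\beta$ for $|y|\le2k^2$.
\item $\displaystyle\|\vt_k(\tau)\|_2\le\|\sigma_k\|_2+C\int_0^\tau\big(\|K\vt_k\|_\cH+k^{-1}\beta\big)ds$.
\item If the layer $k$ is calm as well, then $q_k$ is supported in $Q_k$, and $|V_k|\lesssim k^{-\frac14}\beta$ on $Q_k$.
\end{enumerate}
\end{prop}
\begin{proof}
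By induction on $k$ we may assume that $|G_j|\le\frac1{10}$ and $\operatorname{supp}q_j\subset Q_j$ for $j<k$. On $\{1\le|y_3|\le5\}$ the function $|y|^{-2}$ is square integrable and $|y|^{-3}$ is integrable. Hence \eqref{U} and \eqref{P1} give
\begin{equation}\label{inside}
|\nabla U_j(x)|\lesssim\lambda_j\big(j^{-1}+\|\vt_j\|_2\big),\qquad|\nabla^2U_j(x)|\lesssim\lambda_j/\ell_j,\qquad|x|\le\ell_j/2.
\end{equation}
Summing over $j<k$ and integrating in time, we obtain (1).

For $|x|\le k^2\ell_k$, the estimates \eqref{size}, \eqref{inside} and Lemma \ref{inertia} yield
$$
|v(t,x)|\lesssim\big(\lambda_{k-1}k^{-\frac14}+t^{-\frac14}\big)|x|+k^{\frac43}\lambda_k\ell_k.
$$
The layers $j\ge k$ start in $\{|x|\le2k\ell_k\}$. By Gronwall's lemma their particles satisfy $|x|\lessapprox k^{\frac43}\ell_k$ up to time $T$, which proves the claim on the supports. For $|y|\le2k^2$, the same estimates bound the three parts of \eqref{u}:
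$$
|u_k(y)|\lesssim k^4\frac{\ell_k}{\ell_{k-1}}+k^{\frac43}\frac{\lambda_{k+1}\ell_{k+1}}{\lambda_k\ell_k}+k^2\lambda_k^{-\frac34}\tau^{-\frac14}.
$$
This proves (2).

Lemma \ref{layer}, (2) and $\|\nabla\bq_k\|_2\lesssim k$ give $\|V_k\cdot\nabla\bq_k\|_2\lesssim\|K\vt_k\|_\cH+k^{-1}\beta$. Thus (3) is the $L^2$ estimate for \eqref{theta}.

In case (4), as long as $q_k$ is supported in $Q_k$, the bound on $V_k$ follows from \eqref{K1}, \eqref{P1} and (2). The particles then move by $\lessapprox k^{-\frac14}$, so they do not reach $\partial Q_k$.
\end{proof}

\section{Transfer of the instability}\label{transfer}
We first construct a reference solution in which every layer $k$ stays close to $\bq_k$ up to time $T_k$. The argument is of Lyapunov-Perron type.

\begin{prop}\label{quiet}
There are finite-dimensional spaces $\Sigma_k$ of smooth functions with the following property. For every $n\ge k_0$ there is a layered solution with $\sigma_k\in\Sigma_k$ such that, for $k_0\le k\le n$,
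\begin{equation}\label{Q}
\|\vt_k\|_2\le k^{-\frac34}\quad\text{for }t\le T_k,\qquad\|\nabla\vt_k\|_3\lessapprox k^{-\frac13}\quad\text{for }t\le t_k.
\end{equation}
\end{prop}
\begin{proof}
Let $L_k=(\log k)^5$, and let $\Pi_k$ be the spectral projector of $\cA_k$ on $(1/L_k,\infty)$. It has finite rank. Put $\Sigma_k=B_k(\operatorname{Ran}\Pi_k)$. For $\eta_k\in\operatorname{Ran}\Pi_k$ with $\|\eta_k\|_\cH\le k^{-\frac45}$, we set
$$
\sigma_k=B_k\cA_k^{-1}\eta_k=B_kKB_k\cA_k^{-2}\eta_k,\qquad\text{so that}\quad K\sigma_k=\eta_k.
$$
The operator $B_k$ maps $\cH$ to $H^1$. On symmetric functions supported in $\{|z|\le5\}$, the operator $B_kK$ maps $H^s$ to $H^{s+2}$ for every integer $s\ge0$. Both bounds are uniform in $k$, by \eqref{Hardy} and \eqref{K1}. Hence $\|\sigma_k\|_{H^3}\lessapprox k^{-\frac45}$, and by iteration $\sigma_k$ is smooth. Thus each $\eta=(\eta_k)_{k_0\le k\le n}$ in a product of finite-dimensional closed balls defines a layered solution.

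For this solution let
$$
\cN_k=(\partial_\tau-\cA_k)K\vt_k=-K\Div(V_kq_k)-\cA_kK\vt_k.
$$
It depends continuously on $(\eta,\tau)$, with values in $\cH$. Let $\cN_k^\sharp(\tau)$ be its radial projection on the ball of $\cH$ of radius $k^{-\frac9{10}}\beta(\tau)$. The map
$$
\eta\longmapsto\Big(-\int_0^{L_k}e^{-s\cA_k}\Pi_k\cN_k^\sharp(s)\,ds\Big)_{k_0\le k\le n}
$$
is continuous and sends the product of balls into itself. We take a fixed point, given by Brouwer's theorem.

Suppose that, for some $T\ge0$ and every $k$, we have $\|\vt_k\|_2\le k^{-\frac34}$ for $t\le\min(T,T_k)$. Then Proposition \ref{calm} applies to the layer $k$ on this interval. By \eqref{theta},
$$
\cN_k=-K\Big[\Div(V_k\vt_k)+(K\vt_k)^h\cdot\nabla_h\bq_k+\big((K_{G_k}-K)\vt_k+K_{G_k}\bq_k+u_k\big)\cdot\nabla\bq_k\Big].
$$
From \eqref{mult}, \eqref{K1}, \eqref{K2} and Lemma \ref{layer} we get
$$
\|\cN_k\|_\cH\lessapprox k^{-\frac14}\beta\|\vt_k\|_2+k^{-1}\beta\lesssim k^{-1}\beta.
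$$
So $\cN_k=\cN_k^\sharp$ on the interval. Duhamel's formula and the fixed point equation then give
$$
K\vt_k(\tau)=\int_0^\tau e^{(\tau-s)\cA_k}(1-\Pi_k)\cN_k^\sharp\,ds-\int_\tau^{L_k}e^{(\tau-s)\cA_k}\Pi_k\cN_k^\sharp\,ds.
$$
The operators under both integrals have norm at most $e$, whence $\|K\vt_k\|_\cH\lessapprox k^{-\frac9{10}}$. By Proposition \ref{calm}(3), $\|\vt_k\|_2\lessapprox k^{-\frac45}$. This improves the assumed bound. As there are finitely many layers, the first estimate in \eqref{Q} follows by continuity in $T$.

Now let $t\le t_k\le T_{k+1}$. By Proposition \ref{calm}(2), the layers $j>k$ lie in $\{|x|\le(k+1)^2\ell_{k+1}\}$. Hence $|\nabla U_{>k}|\lesssim\ell_k^{-2}\sum_{j>k}\|\rho_j\|_1$ on $\ell_kM_kQ_k$. Together with \eqref{inside} and Lemma \ref{inertia}, this gives $|\nabla u_k|\le k^{-10}\beta$ on $Q_k$. Since $|Q_k|\lesssim k^2$, we deduce from \eqref{K1}, \eqref{K2} and \eqref{P1} that
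$$
\|\nabla V_k\|_{L^\infty(Q_k)}\lesssim k^{-\frac12}\beta,\qquad\|V_k\|_{W^{1,3}(Q_k)}\lesssim k^{-\frac13}\beta+k^{\frac13}\|\vt_k\|_2\lesssim k^{-\frac13}\beta.
$$
Differentiating \eqref{theta}, we obtain $\frac d{d\tau}\|\nabla\vt_k\|_3\lesssim k^{-\frac12}\beta\|\nabla\vt_k\|_3+k^{-\frac13}\beta$. The second estimate in \eqref{Q} follows.
\end{proof}

We next show that one additional layer, however small, destabilizes all the others.

\begin{prop}\label{cascade}
Let $(v,\rho)$ be the solution of Proposition \ref{quiet}. Let $(\tilde v,\tilde\rho)$ be the layered solution obtained by adding to its datum the layer $n+1$, with $\sigma_{n+1}=0$. Then, for every $k_0\le k\le n$, at least one layer $j\le k$ of $\tilde\rho$ fails to be calm on $[0,t_k]$.
\end{prop}
\begin{proof}
We argue by downward induction on $k$, and mark with a tilde the quantities attached to the second solution. Assume for contradiction that its layers $j\le k$ are all calm on $[0,t_k]$. By \eqref{times}, Proposition \ref{calm} applies on this interval to both solutions, for all indices up to $k+1$. If $k<n$, the induction hypothesis gives
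\begin{equation}\label{exit}
\|\tilde\vt_{k+1}\|_2>(k+1)^{-\frac14}\quad\text{at some time }t\le t_{k+1}.
\end{equation}

\emph{Step 1: the larger layers.} For $j\le k$ let $\delta_j=\tilde q_j-q_j$ and $d_j=\|\delta_j\|_2$, and set
$$
E=\max_{j<k}d_j+\max_{j\le k}|\tilde G_j-G_j|,\qquad d_k^*(t)=\max_{[0,t]}d_k.
$$
These quantities vanish at $t=0$, and $E=0$ if $k=k_0$. We have
\begin{equation}\label{delta}
\lambda_j^{-1}\partial_t\delta_j+\tilde V_j\cdot\nabla\delta_j=-\big(K_{\tilde G_j}\delta_j+(K_{\tilde G_j}-K_{G_j})q_j+\tilde u_j-u_j\big)\cdot\nabla q_j.
\end{equation}
By \eqref{Q} and Lemma \ref{layer},
\begin{equation}\label{gradq}
\|Kq_j\|_\cH\lesssim1,\qquad\|\nabla q_j\|_2\lesssim j,\qquad\|u\cdot\nabla q_j\|_2\lesssim\|u\|_\cH\quad(u\in\cH).
\end{equation}
For $i\le k$ we subtract the formulas \eqref{U} for the two solutions. Using $\int_{Q_i}|y|^{-2}dy\lesssim\log i$, we find
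\begin{equation}\label{dU}
\begin{aligned}
|\nabla(\tilde U_i-U_i)|+\ell_i|\nabla^2(\tilde U_i-U_i)|&\lesssim\lambda_i(d_i+E)\log i,&&|x|\le\ell_i/2,\\
|\tilde U_i-U_i|&\lesssim i^2\lambda_i\ell_i^2(d_i+E)/|x|,&&|x|\ge10i\ell_i.
\end{aligned}
\end{equation}
Moreover, if $j\le k$, $i>j$ and $|x|\ge\ell_j/2$, then \eqref{size} and Proposition \ref{calm}(2) give, for both solutions,
$$
|U_i(x)|+|x||\nabla U_i(x)|\lesssim i^2\lambda_i\ell_i^2/|x|.
$$
We insert these bounds and \eqref{inside} in \eqref{u}. Since $\lambda_i\ell_i^2\le i^{-39}\lambda_{i-1}\ell_{i-1}^2$, the contributions to $\tilde u_j-u_j$ on $Q_j$, including the effect of $\tilde M_j-M_j$, are bounded by constant multiples of
\begin{equation}\label{table}
\begin{array}{ll}
j^{-17}E&\text{for all the layers }i<j\text{ together},\\
i^{-37}(d_i+E)&\text{for a layer }i\text{ with }j<i\le k,\\
k^{-75}&\text{for all the layers }i\ge\max(k+1,j+2)\text{ together},\\
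j\lambda_j^{-1}t^{-\frac14}&\text{for }w\text{ and }\tilde w.
\end{array}
\end{equation}
In the last two lines the two solutions are estimated separately.

For $j<k$ this list is complete. So \eqref{delta} and \eqref{gradq} give
$$
\frac d{dt}d_j\lesssim\lambda_{k-1}\big(E+k^{-36}d_k+k^{-74}\big)+k^2t^{-\frac14}.
$$
By \eqref{dU} we also have $|\frac d{dt}(\tilde G_j-G_j)|\lesssim\lambda_{k-1}E\log k$ for $j\le k$. Gronwall's lemma and \eqref{times} yield
\begin{equation}\label{E}
E\lesssim k^{-36}d_k^*+k^{-74}\qquad\text{on }[0,t_k].
\end{equation}

\emph{Step 2: the layer $k$.} We use the time $\tau=\lambda_kt\in[0,\tau_*]$, where $\tau_*=61\log k$. For $j=k$, the only contribution missing from \eqref{table} is that of the layer $k+1$. Define
$$
D=\frac1{\lambda_{k+1}\ell_{k+1}^3}\int z\rho_{k+1}\,dx,\qquad\alpha=\frac{\lambda_{k+1}\ell_{k+1}^3}{\lambda_k\ell_k^3},\qquad S=\alpha(\tilde D-D).
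$$
We have $k^{-60}\le\alpha\lessapprox k^{-60}$, and $|D|+|\tilde D|\lesssim k^4$ by Proposition \ref{calm}(2). The mass and the horizontal first moments of $\rho_{k+1}$ vanish by symmetry. A second order Taylor expansion of $\cG$ therefore shows that this layer contributes
$$
-\alpha D\,M_k^{-1}(\partial_z\cG)(M_ky)+O(k^{-73})
$$
to $u_k(y)$ on $Q_k$. The remainder comes from $(\lambda_k\ell_k)^{-1}\|\rho_{k+1}\|_1(k^2\ell_{k+1})^2\ell_k^{-3}\lessapprox k^{-74}$. Its contribution to $\tilde u_k-u_k$ is thus
$$
-S\,\partial_z\cG(y)+O\big(|\tilde G_k||S||y|^{-2}+\alpha k^4E+k^{-73}\big).
$$
With $Y=K\delta_k$, equation \eqref{delta} becomes
\begin{equation}\label{deltak}
\partial_\tau\delta_k+\tilde V_k\cdot\nabla\delta_k=B_kY+S\,\partial_z\cG\cdot\nabla\bq_k+f,
\end{equation}
where
\begin{align*}
f={}&-Y^h\cdot\nabla_h\bq_k-(Y-S\partial_z\cG)\cdot\nabla\vt_k\\
&-\big((K_{\tilde G_k}-K)\delta_k+(K_{\tilde G_k}-K_{G_k})q_k+\tilde u_k-u_k+S\partial_z\cG\big)\cdot\nabla q_k.
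\end{align*}
The function $f$ is symmetric and supported in $Q_k$, and $|y|^{-2}$ is bounded in $L^2(Q_k)\cap L^6(Q_k)$. Hence \eqref{P2}, \eqref{Q}, \eqref{gradq}, \eqref{table} and \eqref{E} give
$$
\|f\|_2\lessapprox k^{-\frac14}(d_k^*+|S|)+k^{-72}\beta.
$$
We apply $K$ to \eqref{deltak}. By \eqref{K1}, \eqref{K2} and Proposition \ref{calm}(4),
$$
\partial_\tau Y=\cA_kY+SF_k+\mathcal R,\qquad\|\mathcal R\|_\cH\lesssim\|f\|_2+k^{-\frac14}\beta d_k.
$$
Set
$$
I=\int_0^{\tau_*}e^{-s}|S|\,ds,\qquad\Theta=\max_{[0,\tau_*]}e^{-\tau}d_k,\qquad R=\int_0^{\tau_*}e^{-s}\big(\|f\|_2+\|\mathcal R\|_\cH\big)ds.
$$
Then $R\lessapprox k^{-\frac14}(\Theta+I)+k^{-72}$. Proposition \ref{RT} gives $\|Y(\tau)\|_\cH\lesssim e^\tau(I+R)$, and the $L^2$ estimate for \eqref{deltak} then gives $\Theta\lesssim I+R$. Absorbing the term in $\Theta$, we conclude that
\begin{equation}\label{R}
\Theta\lessapprox I+k^{-72},\qquad R\lessapprox k^{-\frac14}I+k^{-72}.
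\end{equation}

\emph{Step 3: the sign of $S$.} In this step we restrict to $\tau\le10\log k$. Since $I\lesssim\alpha k^4$, \eqref{R} gives $d_k\le k^{-45}$. By \eqref{dU}, \eqref{E} and Proposition \ref{calm}(1), it follows that
\begin{equation}\label{GG}
|\tilde G_{k+1}-G_{k+1}|\le k^{-40},\qquad|G_{k+1}|+|\tilde G_{k+1}|\lessapprox k^{-\frac34}.
\end{equation}
Consider the layer $k+1$ of either solution, when it is present. We drop its index and use its own time $\tau'=\lambda_{k+1}t\lessapprox1$. Let
$$
P=\int y_3q\,dy=e^{-G}D,\qquad W(\tau')=\int_0^{\tau'}\|K\vt\|_\cH^2\,ds.
$$
By the transport equation and \eqref{mult},
$$
\frac{dP}{d\tau'}=\int qV^z=\langle K\bq,K_G\bq\rangle+\langle K\vt,K_G\vt\rangle+2\int\vt\,(K_G\bq)^z+\int qu^z.
$$
The first term equals $b_{k+1}+O(|G|)$. The second lies between $\frac12\|K\vt\|_\cH^2$ and $2\|K\vt\|_\cH^2$. The third is $O(k^{-1}\|\vt\|_2)$ by \eqref{P1}, and the last is $O(k^{-8}\beta(\tau'))$ by Proposition \ref{calm}(2). Furthermore, Proposition \ref{calm}(3) gives
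\begin{equation}\label{W}
\|\vt\|_2\lessapprox k^{-\frac34}+W^{\frac12}.
\end{equation}
None of these facts requires the layer $k+1$ to be calm. Integrating, and using \eqref{GG} and Young's inequality, we get
\begin{equation}\label{P}
\tfrac14W-k^{-\frac23}\le P(\tau')-P(0)-b_{k+1}\tau'\le3W+k^{-\frac23}.
\end{equation}

Suppose first that $k<n$. Then $\tilde P(0)=P(0)$, and $W\lessapprox k^{-\frac32}$ for the reference solution. Hence $\tilde P-P\ge\frac14\tilde W-3k^{-\frac23}$. Since $\tilde W$ is nondecreasing, \eqref{exit} and \eqref{W} show that $k^{-\frac12}\lessapprox\tilde W$ for $t\ge t_{k+1}$.

Suppose next that $k=n$. Then $D=0$, and $\tilde P(0)=0$ because $\int zg\,dz=0$. So \eqref{P} gives $\tilde P\ge b_{k+1}\tau'-k^{-\frac23}$, and $\tau'\ge1$ for $t\ge t_{k+1}$.

In both cases, using \eqref{GG} and $\lambda_kt_{k+1}\le1$, we obtain
\begin{equation}\label{sign}
S\ge-4\alpha k^{-\frac23}\quad\text{for }0\le\tau\le1,\qquad S\ge\alpha k^{-\frac35}\quad\text{for }1\le\tau\le10\log k.
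\end{equation}

\emph{Step 4: conclusion.} Write $I=I_++I_-$ according to the positive and negative parts of $S$. By \eqref{sign}, and the bound $|S|\lesssim\alpha k^4$ for $\tau\ge10\log k$,
$$
I\gtrsim\alpha k^{-\frac35}\ge k^{-60-\frac35},\qquad I_-\lesssim\alpha\big(k^{-\frac23}+k^{-6}\big)\lesssim k^{-\frac1{15}}I.
$$
Duhamel's formula for $Y$, Proposition \ref{RT} and \eqref{R} now give
$$
e^{-\tau_*}\langle Y(\tau_*),F_k\rangle\ge ck^{-\frac1{100}}I_+-CI_--CR\ge\frac c2k^{-\frac1{100}}I\ge k^{-61}.
$$
Since $e^{\tau_*}=k^{61}$, we find $\|Y(\tau_*)\|_\cH\gtrsim1$. But the layer $k$ is calm in both solutions, so $\|Y\|_\cH\lesssim d_k\le2k^{-\frac14}$. This is a contradiction for $k_0$ large.
\end{proof}

\section{Proof of the main results}\label{proofs}
\subsection{Existence}\label{existence}
Consider a sequence of smooth solutions $(v^n,\rho^n)$ whose data converge to $(v_0,\rho_0)$ in $L^2\times L^2$. One is obtained by convolving the data with radial mollifiers. By the energy bounds and the Aubin-Lions lemma, along a subsequence $v^n\to v$ in $L^2_\loc(\RR_+\times\RR^3)$, and $(v^n,\rho^n)\to(v,\rho)$ weakly in $L^2$, locally uniformly in time. The limit solves \eqref{B}.

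To pass to the limit in the term $\iint\rho^n(v^n)^z$ of the energy identity, we need $\rho^n$ to be uniformly small in $L^2$ near spatial infinity on bounded time intervals. The density equation is linear in $\rho$ and contracts $L^2$. So it is enough to check this for its solutions $\varrho^n$ with drift $v^n$ and a fixed datum in $\mathcal C_c^\infty$. If $\psi_R$ is a cut-off to $\{|x|\ge R\}$, then
$$
\frac d{dt}\int\psi_R(\varrho^n)^2\lesssim R^{-1}\|v^n\|_2\|\varrho^n\|_4^2+\kappa R^{-2}\|\varrho^n\|_2^2,
$$
which gives the claim. Hence $(v,\rho)$ is a Leray solution.

By Proposition \ref{Strong} and \eqref{enst}, $v$ satisfies \eqref{growth} and belongs to $L^2_\loc((0,\infty);H^2)$. The equation then gives $\partial_tv\in L^2_\loc((0,\infty);L^2)$, so that $v\in\mathcal C((0,\infty);H^1)$. This proves Theorem \ref{thm1}(1).

\subsection{Uniqueness}
Under the assumptions of Theorem \ref{thm1}(2), Proposition \ref{Kato} shows that the solution just constructed has $v\in\mathcal C(\RR_+;L^2\cap L^3)$. It therefore satisfies the energy equality. A Leray solution which agrees with it on $[0,t_0]$ is thus a Leray solution starting from $t_0$. By Proposition \ref{DL}, the data at $t_0$ satisfy the same assumptions. Hence it suffices to prove that two Leray solutions $(v^i,\rho^i)$, $i=1,2$, agree on a short interval $[0,T]$, with $T\le1$. In this proof the constants may depend on $\kappa$ and on the data.

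By Proposition \ref{Kato}, $v^i=e^{t\Delta}v_0+\mathcal B(v^i,v^i)+a^i$, where
$$
\mathcal B(u,u')=-\int_0^te^{(t-s)\Delta}\mathcal P\Div(u\otimes u')\,ds,\qquad a^i=\int_0^t\mathcal O(t-s)\star\rho^i(s)\,ds.
$$
The Oseen kernel $\mathcal O(s)$ of $e^{s\Delta}\mathcal P(\,\cdot\,e_z)$ satisfies $|\nabla^m\mathcal O(s,x)|\lesssim(|x|+\sqrt s)^{-3-m}$, see \cite{LR}. This majorant has norm $Cs^{-\frac{1+m}2}$ in $L^{\frac32,1}$. Let $\varrho^i\ge|\rho^i|$ solve the density equation with drift $v^i$ and datum $|\rho_0|$. In both cases of the theorem, Proposition \ref{DL} gives $\|\varrho^i(s)\|_{L^{3,\infty}}\lesssim s^{-\frac14}$.

\emph{The flows.} Let $|x-x'|=\delta$. We use the bound on $\mathcal O$ when $t-s\le\delta^2$, and the bound on $\nabla\mathcal O$ otherwise. This gives
\begin{equation}\label{LL}
|a^i(t,x)-a^i(t,x')|\lesssim\int_0^t\min\Big(\frac1{\sqrt{t-s}},\frac\delta{t-s}\Big)s^{-\frac14}ds\lesssim t^{-\frac14}\mu(\delta).
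\end{equation}
Let $[\,\cdot\,]$ denote the H\"older seminorm of order $\frac14$. As $t\to0$,
$$
[\mathcal B(v^i,v^i)(t)]\lesssim t^{-\frac98}\int_0^{t/2}\|v^i\|_6^2\,ds+\int_{t/2}^t(t-s)^{-\frac58}\|v^i\|_\infty^2\,ds=o(t^{-\frac58}).
$$
Since $v_0\in L^3$ and $a^i$ is bounded in $H^{7/4}$, it follows that $[v^i(t)]=o(t^{-\frac58})$. Consequently
$$
\|\nabla\mathcal B(v^i,v^i)(t)\|_\infty\lesssim t^{-\frac32}\int_0^{t/2}\|v^i\|_6^2\,ds+\int_{t/2}^t(t-s)^{-\frac78}\|v^i\|_\infty[v^i]\,ds=o(t^{-1}).
$$
We also have $\|\nabla e^{t\Delta}v_0\|_\infty=o(t^{-1})$. Thus, for $T$ small and $t\le T$,
\begin{equation}\label{modulus}
\|v^i(t)\|_\infty\le t^{-\frac12},\qquad|v^i(t,x)-v^i(t,x')|\le\frac{|x-x'|}{4t}+Ct^{-\frac14}\mu(|x-x'|).
\end{equation}
By Lemma \ref{Osgood}, for every continuous path $\mathsf W$ starting at $0$ the equation
$$
X^i_t(y)=y+\int_0^tv^i(s,X^i_s(y))\,ds+\sqrt{2\kappa}\,\mathsf W_t
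$$
has a unique solution. Taking for $\mathsf W$ a Brownian motion, we have
\begin{equation}\label{FK}
\int\varphi\,\rho^i(t)\,dx=\mathbb E\int\varphi(X^i_t(y))\rho_0(y)\,dy,
\end{equation}
and the same formula relates $\varrho^i$ to $|\rho_0|$. Indeed, this is classical for mollified drifts and $\varphi\in\mathcal C_c$. It passes to the limit by the uniqueness of trajectories and Proposition \ref{DL}, and then extends to all Borel functions $\varphi\in L^1(\varrho^i(t)dx)$.

\emph{Comparison of the flows.} Let $Z(t)$ be the supremum of $|X^1_s(y)-X^2_s(y)|$ over $s\le t$, $y\in\RR^3$ and all paths. Then $Z(t)\le4\sqrt t$. By \eqref{FK},
$$
(a^1-a^2)(t,x)=\int_0^t\mathbb E\int\big(\mathcal O(t-s,x-X^1_s(y))-\mathcal O(t-s,x-X^2_s(y))\big)\rho_0(y)\,dy\,ds.
$$
When $t-s\le Z(t)^2$ we estimate the two kernels separately. Otherwise their difference is at most $CZ(t)(|x-X^1_s(y)|+\sqrt{t-s})^{-4}$. Using \eqref{FK} for $\varrho^i$, we obtain as in \eqref{LL}
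$$
\|(a^1-a^2)(t)\|_\infty\lesssim t^{-\frac14}\mu(Z(t)).
$$
The difference $u=v^1-v^2$ solves $u=\mathcal Lu+a^1-a^2$, where $\mathcal Lu=\mathcal B(v^1,u)+\mathcal B(u,v^2)$. Since $\|v^i(s)\|_\infty=o(s^{-\frac12})$, for $T$ small the operator $\mathcal L$ has norm at most $\frac12$ for each of the norms $\sup_{s\le t}s^{\frac14}\|u(s)\|_p$, with $p=6$ or $p=\infty$. The first of these norms is finite for $u$, so that $u=\sum_{m\ge0}\mathcal L^m(a^1-a^2)$. The second then gives $\|u(t)\|_\infty\lesssim t^{-\frac14}\mu(Z(t))$.

Together with \eqref{modulus}, this shows that $Z$ satisfies the assumptions of Lemma \ref{Osgood}. Hence $Z=0$, and the two solutions agree on $[0,T]$. Theorem \ref{thm1} is proved.

\subsection{Non-uniqueness}
Let $\rho_0^n$ be the datum given by Proposition \ref{quiet}. For each $k$, the corresponding functions $\sigma_k^n$ are bounded in the finite-dimensional space $\Sigma_k$. Along a diagonal subsequence, $\sigma_k^n\to\sigma_k$ for every $k$. Define $\rho_0$ by \eqref{data} with $n=\infty$.

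The layers have disjoint supports, so $\rho_0$ is smooth away from the origin. On the $k$-th layer we have $|x|\le2k\ell_k$ and $|\rho_0|\lesssim\lambda_k/\ell_k$. Since $\log(k\lambda_k)=o(|\log\ell_k|)$, this gives $|\rho_0(x)|\le C_\eps|x|^{-1-\eps}$. By \eqref{size}, $\rho_0^n\to\rho_0$ in $L^p$ for every $p<3$.

For $s\in[0,1]$ let $(v^{n,s},\rho^{n,s})$ be the smooth solution with zero initial velocity and initial density
$$
\rho_0^n+s\frac{\lambda_{n+1}}{\ell_{n+1}}\bq_{n+1}\Big(\frac\cdot{\ell_{n+1}}\Big).
$$
These data converge to $\rho_0$ in $L^2$, uniformly in $s$. Let $\|\cdot\|_*$ be the supremum norm on $[0,t_{k_0}]\times\{|x|\le1\}$.

We apply Proposition \ref{cascade} with $k=k_0$. At some time $t\le t_{k_0}$ we have $\|\delta_{k_0}\|_2\ge k_0^{-\frac14}-k_0^{-\frac34}$. Since $G_{k_0}=0$, we have $V_{k_0}(y)=(\lambda_{k_0}\ell_{k_0})^{-1}v(\ell_{k_0}y)$, and likewise for the second solution. Hence \eqref{delta} and \eqref{gradq} give $\|\delta_{k_0}\|_2\le C(k_0)\|v^{n,1}-v^{n,0}\|_*$. There is therefore $c_0>0$, independent of $n$, such that
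$$
\|v^{n,1}-v^{n,0}\|_*\ge c_0.
$$
By continuity in $s$, for each $c\in[0,c_0]$ we can choose $s_n$ with $\|v^{n,s_n}-v^{n,0}\|_*=c$.

On $[0,1]$ all these velocities are bounded in $H^{7/4}$, by the first part of the proof of Lemma \ref{inertia}. Their time derivatives are bounded in $H^{-1/4}$. They thus form a relatively compact set for $\|\cdot\|_*$. We first extract a subsequence along which $(v^{n,0},\rho^{n,0})$ converges as in Section \ref{existence} to a solution $(v_{(0)},\rho_{(0)})$. For each $c\in(0,c_0]$, a further subsequence of $(v^{n,s_n},\rho^{n,s_n})$ converges to a solution $(v_{(c)},\rho_{(c)})$. These are Leray solutions with the data $(0,\rho_0)$ and the properties of Theorem \ref{thm1}(1). They are pairwise distinct, because
$$
\|v_{(c)}-v_{(0)}\|_*=c.
$$

Finally, on $[0,1]$ the $H^{7/4}$ bound shows that $(\partial_t-\Delta)v_{(c)}$ is bounded in $L^2$. Hence $v_{(c)}$ belongs to $\mathcal C(\RR_+;H^1)\cap L^2_\loc(\RR_+;H^2)$ and satisfies the energy equality. The continuity of $\rho_{(c)}$ with values in $L^p$ follows from Proposition \ref{DL}. This completes the proof of Theorem \ref{thm2}.

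\end{document}
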